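\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xh}{\widehat{x}}
\newcommand{\Ep}{E^{\mathrm{poly}}}

\title{On the Optimality of Message Passing\\ with Arbitrary Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate message passing (AMP) estimates a random vector $x$ from
$y=Ax+w$ with a bounded number of multiplications by $A$ and $A\T$, and it is
often Bayes-optimal when $A$ is random. For other matrices it may diverge,
and its convergent variants have no comparable guarantee of accuracy.
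We give one randomized message passing algorithm that has such guarantees for
every matrix. The noise is Gaussian, and the prior is separable with bounded
scalar posterior variance, but need not be log-concave. The algorithm always
converges to the posterior mean. With a number of multiplications that does
not depend on the dimensions, it matches, to any given accuracy, every
polynomial estimator of fixed degree and every fixed number of iterations of
any message passing method with Lipschitz denoisers, even when these are tuned
to the matrix. It is also Bayes-optimal at dimension-free cost up to the first
phase transition, in the sense that it suffices for the posterior mean to be
asymptotically Lipschitz, uniformly over the given and all lower
signal-to-noise ratios. The costs depend on $A$ only through its spectral
norm, although they are very large.
\end{abstract}

\section{Introduction}

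Suppose that a vector $x\in\R^n$ with independent components $x_j\sim P_j$ is
observed through
\begin{equation}\label{eq:model}
 y=Ax+w,\qquad w\sim\mathcal N(0,I_m),
\end{equation}
where the matrix $A\in\R^{m\times n}$ and the priors $P_j$ are known. The
minimum mean-squared error (MMSE) estimate is the posterior mean
$\mu=\E(x|y)$. For the sparse and discrete priors of compressed sensing and
communications, it is an $n$-dimensional integral with no convex structure.

AMP \cite{DMM} and generalized AMP (GAMP) \cite{GAMP} approximate $\mu$ by
alternating matrix-vector products with scalar denoising. When $A$ is large
and i.i.d.\ Gaussian, their error follows a state evolution \cite{BM}. It
approaches the MMSE when that recursion has a unique fixed point
\cite{RP,BMDK}, and no first-order method does better \cite{CMW}.

Rangan, Schniter, Fletcher and Sarkar \cite{RSFS} asked what remains of this
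theory for an arbitrary matrix. They showed that enough damping makes GAMP
globally convergent for Gaussian priors and locally stable for strictly convex
penalties. Later work has gone in two directions. The first enforces
convergence, as in the double-loop method of \cite{ADMM}. The limit is then a
stationary point of an approximate free energy, whose relation to $\mu$ is
unknown for general $A$. The second enlarges the class of matrices.
Orthogonal and vector AMP (VAMP) \cite{OAMP,VAMP} handle rotationally
invariant ensembles, and universality theorems \cite{DSL,WZF,GJKP} extend
state evolution to delocalized matrices with little or no randomness. In these
results the algorithm is matched to a class of matrices, and its guarantees
hold within that class.

Sampling methods do apply to individual matrices. They are known to be
efficient when the spectrum of $A\T A$ is narrow \cite{BB,EKZ}, in other
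regimes where the posterior is a log-concave mixture of product measures
\cite{MWu}, and when posterior covariances stay bounded along a localization
process that continues until $x$ is essentially revealed \cite{CE,HMRW}. These
are conditions for sampling, which is a more demanding task than estimation.

In this paper we introduce \emph{bootstrap message passing} (BMP), and analyze
it with no randomness, incoherence or sparsity assumption on $A$. The
algorithm never runs a message passing recursion at the true signal-to-noise
ratio (SNR). It adds noise to $y$ until the recursion is a contraction, uses
it to draw a synthetic signal and a synthetic observation, and repeats this on
the synthetic data. A fixed alternating sum of the synthetic signals then
cancels the effect of the added noise. Theorem~\ref{thm:conv} shows that this
converges to $\mu$ for every matrix.

The first main result is unconditional. On every matrix, BMP at
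dimension-free cost is exactly as accurate as polynomial estimators of bounded
degree (Theorem~\ref{thm:poly}). Such estimators are a standard benchmark for
efficient computation \cite{SW}, and the best one of degree $D$ has
$nm^{O(D)}$ coefficients. The closest earlier result that we know is the
equivalence of AMP and low-degree polynomials in rank-one estimation with
Gaussian noise, due to Montanari and Wein \cite{MWein}. We deduce that BMP is
optimal among message passing methods, one matrix at a time
(Theorem~\ref{thm:mp}). No choice of damping, preset stepsizes, bounded linear
filters or Lipschitz denoisers beats its limiting performance in a bounded
number of iterations.

The second main result says when this performance is Bayes-optimal. A working
principle of statistical physics is that computationally hard phases come
with phase transitions \cite{ZK}. Theorem~\ref{thm:bayes} proves a form of
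this principle for all matrices: BMP attains the MMSE at dimension-free cost
if the posterior is thermodynamically stable at the given SNR and below. The
hypothesis concerns only typical observations, and it tolerates errors $o(n)$
in the free energy.

These are results about what is possible at a cost linear in the size of $A$.
The constants are doubly exponential in the degree or in the inverse accuracy,
and we do not propose BMP as a practical replacement for AMP.

\emph{Notation}: We write $|\cdot|$ for the Euclidean norm, and
$\|\cdot\|_2$ and $\|\cdot\|_F$ for the spectral and Frobenius norms. For
random vectors of any length, $\langle u,v\rangle=\E(u\T v)/n$ and
$\|u\|^2=\langle u,u\rangle$. The quadratic Wasserstein distance for $|\cdot|$
is $\mathcal W$. Each occurrence of $\xi$ is a fresh standard Gaussian vector.

\section{Bootstrap Message Passing}

\subsection{Assumptions and the SNR Path}

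For $r\in\R$ and $\gamma\ge0$, let
$P_j^{r,\gamma}(dx)\propto e^{rx-\gamma x^2/2}P_j(dx)$. These are the scalar
posteriors used by sum-product GAMP. We assume throughout that $\E x_j=0$ and
\begin{equation}\label{eq:ass}
 \Var(P_j^{r,\gamma})\le1\quad\text{for all }j,r,\gamma,
 \qquad\qquad \|A\|_2^2\le\Lambda,
\end{equation}
where $\Lambda\ge1$ bounds the peak SNR. After centering and scaling, this
covers all priors with bounded support, all strongly log-concave priors, and
Bernoulli-Gaussian priors. For $r\in\R^n$, put
$P^{r,\gamma}=\prod_jP_j^{r_j,\gamma}$ and let $g_\gamma(r)$ be its mean. By
\eqref{eq:ass}, $g_\gamma$ is 1-Lipschitz, $x$ has moments of all orders, and
$\|x\|\le1$.

It is convenient to treat all lower SNRs together. Let $\beta_s$ be a Brownian
motion with $\beta_1=w$, and set
\begin{equation}\label{eq:path}
 \theta_s=sAx+\beta_s,\qquad \mu_s=\E(x|\theta_s),\qquad 0\le s\le1 .
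\end{equation}
Thus $\theta_1=y$, and $\theta_s$ is an observation at $s$ times the true SNR.
For $s<s'$, conditionally on $x$ and on the path from time $s'$ onward, the
law of $\theta_s$ is $\mathcal N\big((s/s')\theta_{s'},\,s(1-s/s')I\big)$. The
posterior is
\begin{equation}\label{eq:post}
 P(dx|\theta_s)\propto\exp\big(x\T A\T\theta_s-\tfrac s2|Ax|^2\big)
 \prod_jP_j(dx_j).
\end{equation}

\subsection{The Ideal Iteration}

Fix $\rho=1/(8\Lambda)$. Starting from $y^0=y$, define the \emph{ideal chain}
by three draws for each $j\ge1$:
\[
 \theta^j\sim P(\theta_\rho\,|\,y=y^{j-1}),\qquad
 x^j\sim P(x\,|\,\theta_\rho=\theta^j),\qquad
 y^j\sim P(y\,|\,\theta_\rho=\theta^j,\,x=x^j).
\]
Each triple $(\theta^j,x^j,y^j)$ has the law of $(\theta_\rho,x,y)$. The
$k$th ideal estimate is
\begin{equation}\label{eq:ideal}
 \xh^k=\sum_{j=1}^k(-1)^{j-1}\binom kj\,\E(x^j|y),
 \qquad E_k=\|\xh^k-\mu\| .
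\end{equation}
Note that $E_k^2$ is its excess MSE per component over the MMSE.

To explain the coefficients, let $Qf=\E(f(y)|\theta_\rho)$. The adjoint is
$Q^*q=\E(q(\theta_\rho)|y)$, and $T=Q^*Q$ is the transition operator of the
chain $y^j$. It is self-adjoint, with spectrum in $[0,1]$. Since
$Q\mu=\mu_\rho$, we have $\E(x^j|y)=T^j\mu$, and therefore
\begin{equation}\label{eq:land}
 \mu-\xh^k=(I-T)^k\mu .
\end{equation}
So \eqref{eq:ideal} extrapolates the sequence $T^j\mu$, which can be simulated
for $j\ge1$, back to $j=0$.

\subsection{Implementation and Convergence}

Only the draw of $x^j$ is nontrivial. Algorithm~\ref{alg} performs it with an
inner loop. There,
\[
 B=\tfrac14I-\rho A\T A,\qquad
 N_L=\frac12\sum_{l=0}^L\binom{1/2}{l}(-4\rho A\T A)^l ,
\]
so that $N_L$ is a truncated series for $B^{1/2}$. Line~\ref{l:r} has the form
of an AMP update. The denoiser output is replaced by a sample, and noise is
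injected in place of an Onsager correction. In total, the algorithm uses
$O(RkL^2)$ multiplications by $A$ and $A\T$, and $O(RkL)$ rounds of scalar
sampling.

\begin{algorithm}[t]
\caption{Bootstrap message passing}\label{alg}
\begin{algorithmic}[1]
\REQUIRE $A$, $y$, the priors, $\rho=1/(8\Lambda)$, and integers $k,L,R\ge1$.
\FOR{$i=1,\dots,R$}
 \STATE $y^0=y$
 \FOR{$j=1,\dots,k$}
  \STATE $\theta^j=\rho y^{j-1}+\sqrt{\rho(1-\rho)}\,\xi$, \quad $r=0$
  \FOR{$l=1,\dots,L$}
   \STATE draw $u\sim P^{r,1/4}$ componentwise
   \STATE $r\gets\frac14u+A\T(\theta^j-\rho Au)+N_L\xi$ \label{l:r}
  \ENDFOR
  \STATE draw $x^j\sim P^{r,1/4}$ componentwise
  \STATE $y^j=\theta^j+(1-\rho)Ax^j+\sqrt{1-\rho}\,\xi$
 \ENDFOR
 \STATE $z^i=\sum_{j=1}^k(-1)^{j-1}\binom kj x^j$
\ENDFOR
\RETURN $\xh=(z^1+\dots+z^R)/R$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:conv}
For every matrix and prior satisfying \eqref{eq:ass}:
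\begin{enumerate}
\item[(a)] $E_k$ decreases to zero as $k\to\infty$.
\item[(b)] With $c_j=\langle x,x^j\rangle$ computed along the ideal chain,
\[
 \|\xh^k-x\|^2=\|x\|^2+\sum_{j=1}^{2k}(-1)^j\binom{2k}{j}c_j .
\]
\item[(c)] The output of Algorithm~\ref{alg} satisfies
$\|\xh-\xh^k\|\le2^k\big(3R^{-1/2}+2^{1-L}\big)$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof} See Appendix~\ref{app:conv}. \end{IEEEproof}

Part (b) takes the place of a state evolution. It is exact in finite
dimensions, and its $2k$ scalars can be estimated by simulation. Part (c) says
that $\xh^k$ can be computed to accuracy $\eps$ with a number of
multiplications that depends only on $k$ and $\eps$. Part (a) gives no rate,
and no uniform rate should be expected in a hard phase. The rest of the paper
determines what is achieved when $k$ does not grow with the dimensions.

\subsection{Relation to Earlier Methods}

Equation \eqref{eq:land} is Landweber's iteration \cite{Land} for the linear
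equation $Q\mu=\mu_\rho$. Alternating binomial sums along a resampling chain
are familiar from iterated bootstrap bias reduction \cite{HM,Kol}, which gives
the algorithm its name. The inner loop is a Gibbs sampler for the
Hubbard--Stratonovich decomposition, used for related purposes in
\cite{BB,MWu}. The path \eqref{eq:path} is Eldan's stochastic localization
\cite{Eldan}. Our analysis along it adapts the log-convexity method for
backward uniqueness \cite{AN}, and in particular the monotonicity of Rayleigh
quotients that Klartag and Putterman \cite{KP} proved for log-concave
measures.

\section{Optimality for Arbitrary Matrices}

\subsection{Polynomial Estimators}

Let $\Ep_D=\min_p\|p(y)-\mu\|$, where $p:\R^m\to\R^n$ ranges over polynomial
maps of degree at most $D$. The coefficients may depend on $A$ and the prior
in any way.

\begin{theorem}\label{thm:poly}
For every matrix and prior satisfying \eqref{eq:ass}, and all $k,D\ge1$,
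\begin{align}
 E_k&\le\Ep_D+\sqrt{\frac{(8\Lambda)^{D}}{2k}},\label{eq:up}\\
 \Ep_D&\le E_k+\sqrt k\,\exp\Big(-\frac{D}{8\log(3D+3)}\Big).\label{eq:down}
\end{align}
\end{theorem}
\begin{IEEEproof} See Appendix~\ref{app:poly}. \end{IEEEproof}

Hence, for any sequence of problems with a common $\Lambda$,
\begin{equation}\label{eq:equiv}
 \lim_{k\to\infty}\limsup_{n\to\infty}E_k
 =\lim_{D\to\infty}\limsup_{n\to\infty}\Ep_D .
\end{equation}
This gives a necessary and sufficient condition. BMP converges to the MMSE
estimate at a dimension-free rate exactly when polynomials of bounded degree
can approach the MMSE.

\subsection{Message Passing Estimators}

\begin{definition}\label{def:mp}
A \emph{message passing estimator of size $J$} is the last vector $u^J$ of a
recursion in $\R^n$ of the form
\[
 v^l=W_ly+\sum_{i<l}W_{li}u^i,\qquad
 u^l_j=f_{lj}(v^1_j,\dots,v^l_j),\qquad l=1,\dots,J,
\]
where the matrices have spectral norm at most $J$ and the functions $f_{lj}$
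are $J$-Lipschitz. The matrices and functions may depend arbitrarily on $A$
and the prior, but not on $y$.
\end{definition}

This class contains any fixed number of iterations of the damped GAMP of
\cite{RSFS}, of VAMP, of iterative thresholding and of ADMM, when the
stepsizes are bounded and chosen in advance. It also contains their
long-memory versions, and unrolled networks with bounded trained weights.

\begin{theorem}\label{thm:mp}
For all $J$, $\Lambda$ and $\eps>0$ there is an integer $k$ such that, for all
$m,n$, every matrix and prior satisfying \eqref{eq:ass}, and every message
passing estimator of size $J$,
\[
 \|\xh^k-x\|\le\|u^J-x\|+\eps .
\]
\end{theorem}
\begin{IEEEproof} See Appendix~\ref{app:mp}. \end{IEEEproof}

The algorithm is not told which competitor it has to match, or which ensemble
$A$ came from.

\section{Bayes Optimality up to the First Phase Transition}

\subsection{A Stability Condition}

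By \eqref{eq:post}, $\mu_s$ is a function of $A\T\theta_s$. For $K\ge1$,
define
\begin{equation}\label{eq:Delta}
 \Delta(K)=\sup_{0\le s\le1}\ \inf_{\varphi}\ \|\mu_s-\varphi(A\T\theta_s)\|,
\end{equation}
where $\varphi:\R^n\to\R^n$ ranges over all $K$-Lipschitz maps. These maps need
not be separable or efficiently computable. We call a sequence of problems
with a common $\Lambda$ \emph{stable} if $\Delta(K)\to0$ for some fixed $K$.

\begin{theorem}\label{thm:bayes}
For all $K,\Lambda\ge1$ and $\eps\in(0,1)$ there are $\delta>0$ and an integer
$k$, with
\[
 \log k\le C(K,\Lambda)\,\eps^{-2}\log(2/\eps),
\]
such that $E_k\le\eps$ for every matrix and prior satisfying \eqref{eq:ass}
and $\Delta(K)<\delta$. In particular, both sides of \eqref{eq:equiv} vanish
for every stable sequence.
\end{theorem}
\begin{IEEEproof} See Appendix~\ref{app:bayes}. \end{IEEEproof}

Stability follows from the thermodynamic condition that the free energy have
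a nondegenerate minimum. Let
\[
 \Gamma(K)=\sup_{0\le s\le1}\frac1n\,\E\sup_{u\in\R^n}
 \Big\{\log\E\big(e^{u\T(x-\mu_s)}\,\big|\,\theta_s\big)-\frac K2|u|^2\Big\}.
\]

\begin{proposition}\label{prop:free}
$\Delta(K)^2\le2K\,\Gamma(K)$.
\end{proposition}
\begin{IEEEproof} See Appendix~\ref{app:bayes}. \end{IEEEproof}

By the Gibbs variational principle, $\Gamma(K)\to0$ says that moving the mean
of a typical posterior by a distance $a\sqrt n$ costs a relative entropy of at
least $na^2/(2K)-o(n)$. This excludes phase coexistence and critical points.
It allows metastable states of higher free energy, and it places no condition
on SNRs above the true one.

A first-order transition does violate stability. Indeed,
$\|A\T(\theta_s-\theta_{s-h})\|^2\le h^2\Lambda^2+h\Lambda$, and $\mu_{s-h}$ is
the best approximation of $\mu_s$ by a function of $\theta_{s-h}$. So, for
$h\le\min(s,1/\Lambda)$,
\begin{equation}\label{eq:cont}
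 \|\mu_s-\mu_{s-h}\|\le\Delta(K)+K\sqrt{2\Lambda h}.
\end{equation}
The square of the left side is the drop in the MMSE between the two SNRs.
Thus the limiting MMSE of a stable sequence has no jump.

Theorem~\ref{thm:bayes} has a partial converse. Appendix~\ref{app:conv} shows
that $\xh^k$ is a $2^k$-Lipschitz function of $A\T y$. Applying this to the
matrices $\sqrt sA$ gives $\Delta(2^k)\le\sup_sE_k(\sqrt sA)$. Therefore
dimension-free convergence, uniformly over the lower SNRs, requires
$\lim_{K\to\infty}\limsup_n\Delta(K)=0$. Stability asks that this limit be
reached at a finite $K$.

\subsection{Examples of Matrices}

\paragraph{Large i.i.d.\ Gaussian matrices}
Take an i.i.d.\ prior. Bayesian AMP, with its parameters set by state
evolution, satisfies Definition~\ref{def:mp}. Applying Theorem~\ref{thm:mp}
conditionally on $A$ shows that BMP attains the error of the state evolution
fixed point reached by AMP \cite{BM}. This includes the easy regime above a
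first-order transition, where Theorem~\ref{thm:bayes} does not apply.

\paragraph{Rotationally invariant matrices}
In the same way, BMP attains the state evolution error of VAMP \cite{VAMP} for
these matrices, and for any others on which that state evolution is valid. It
needs no singular value decomposition and no knowledge of the spectrum beyond
$\Lambda$.

\paragraph{Matrices with a narrow spectrum}
If the eigenvalues of $A\T A$ lie in an interval of length $a<1$, then
Lemma~\ref{lem:cov} below gives $\Delta(1/(1-a))=0$ for every prior in
\eqref{eq:ass}. This is the spectral condition of \cite{BB,EKZ}.

\paragraph{Low-rank matrices and narrowband filters}
Suppose that the negative log-densities of the priors have second derivative
at least one. The Brascamp--Lieb inequality then gives $\Delta(1)=0$ for every
$A$. For fixed $\Lambda$, the cost of reaching the exact MMSE is thus
independent of the peak-to-average ratio of the squared singular values, which
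governs the damping in \cite{RSFS}. For other priors, Theorems~\ref{thm:poly}
and~\ref{thm:mp} still apply to these matrices.

\section*{Conclusions}

Message passing does not need a random matrix in order to be optimal. One
algorithm converges to the posterior mean for every matrix, and at
dimension-free cost it equals the best bounded-degree polynomial and is at
least as good as every message passing method of bounded size. It is
Bayes-optimal whenever the posterior is stable at the given SNR and below.
Three limitations remain. The alternating sum amplifies Monte Carlo noise by a
factor of up to $2^k$, so a practical version would need strong variance
reduction. The peak SNR must be bounded. Finally, we have treated only
additive Gaussian noise. The identity \eqref{eq:land} has analogues for the
general output channels of GAMP, but those would need a different inner loop.

\appendices

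\section{Two Lemmas on Gaussian Channels}

We use three standard facts; see \cite{BGL} for the last two.
\begin{itemize}
\item \emph{Innovations.} If $\theta_s=sz+\beta_s$ with $z$ independent of
$\beta$ and square integrable, then $d\theta_s=\E(z|\theta_s)\,ds+dW_s$ for a
Brownian motion $W$. The Jacobian of the drift is $\Cov(z|\theta_s)$.
\item \emph{Gaussian concentration.} An $\ell$-Lipschitz function of a standard
Gaussian vector deviates from its mean by more than $u$ with probability at
most $2e^{-u^2/(2\ell^2)}$. The same holds for functions of a Brownian path,
with the Cameron--Martin norm.
\item \emph{Brascamp--Lieb inequality.} For a density $e^{-U}$ with
$\nabla^2U\succeq cI$, we have $\Var f\le c^{-1}\E|\nabla f|^2$.
\end{itemize}
The construction in the first lemma is that of the Brownian transport map
\cite{MS}. The argument for the second is from \cite{BB}.

\begin{lemma}\label{lem:lip}
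Let $\|C\|_2^2\le t$, and let $\nu_r$ be the law of $Cx+\xi$ for
$x\sim P^{r,\gamma}$. Then
\[
 \mathcal W(\nu_r,\nu_{r'})\le t^{-1/2}(e^t-1)\,|r-r'| .
\]
Moreover, under $\nu_r$, a 1-Lipschitz function deviates from its mean by more
than $u$ with probability at most $2\exp\big(-u^2/(2e^{2t}+2)\big)$.
\end{lemma}
\begin{IEEEproof}
The process $\omega_s=sx+\beta_s$ in $\R^n$ solves
$d\omega_s=g_{\gamma+s}(r+\omega_s)\,ds+dW_s$, and
\[
 C\omega_t/t+(I-CC\T/t)^{1/2}\xi\sim\nu_r .
\]
The drift is 1-Lipschitz. By Gr\"onwall's inequality, replacing $r$ by $r'$
with $W$ fixed moves $\omega_t$ by at most $(e^t-1)|r-r'|$. Likewise, a change
of $W$ of Cameron--Martin norm $h$ moves $\omega_t$ by at most $\sqrt t\,e^th$.
Both claims follow, the second by Gaussian concentration.
\end{IEEEproof}

\begin{lemma}\label{lem:cov}
Let $x$ have law proportional to
$\exp(b\T x-x\T Hx/2)\prod_jP_j(dx_j)$, where $H\succeq0$.
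\begin{enumerate}
\item[(a)] If $B=\gamma I-H\succ0$ and $r=b+Bx+B^{1/2}\xi$, then the law of $x$
given $r$ is $P^{r,\gamma}$.
\item[(b)] If the eigenvalues of $H$ lie in an interval of length $a<1$, then
$\Cov(x)\preceq I/(1-a)$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Expanding the square, the joint law of $(x,r)$ is proportional to
\[
 \exp\big(r\T x-\tfrac\gamma2|x|^2-\tfrac12(r-b)\T B^{-1}(r-b)\big)
 \prod_jP_j(dx_j)\,dr .
\]
This proves (a). For (b), fix $a'\in(a,1)$ and choose $\gamma$ with
$0\prec B\preceq a'I$. By \eqref{eq:ass}, the negative log-density of $r$ has
Hessian at least $(1/a'-1)I$. The Brascamp--Lieb inequality gives
\[
 \Cov(x)=\E\Cov(x|r)+\Cov(g_\gamma(r))\preceq\Big(1+\frac{a'}{1-a'}\Big)I .
\]
Let $a'$ decrease to $a$.
\end{IEEEproof}

\section{Proof of Theorem \ref{thm:conv}}\label{app:conv}

If $Qf=0$, then the product of $f$ with the density of $y$ is an integrable
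function whose convolution with a Gaussian vanishes. Taking Fourier transforms
gives $f=0$. So $T$ has no kernel, and (a) follows from \eqref{eq:land} and the
spectral theorem. For (b), use $\|\xh^k-x\|^2=\|x\|^2-\|\mu\|^2+E_k^2$, expand
$E_k^2=\langle\mu,(I-T)^{2k}\mu\rangle$, and note that
$c_j=\langle\mu,T^j\mu\rangle$.

For (c), we couple one run of the algorithm, marked by tildes, with the ideal
chain. We have $I/8\preceq B\preceq I/4$. Since $\|4\rho A\T A\|_2\le1/2$ and
$\sum_{l\ge1}|\binom{1/2}{l}|=1$, we also have
$\|N_L-B^{1/2}\|_2\le2^{-L-2}$.

\emph{Inner loop.} In the ideal chain, put $b^j=A\T\theta^j$ and
$r^j=b^j+Bx^j+B^{1/2}\xi$. Let $\pi_b$ be the law of $r^j$ given $b^j=b$. By
Lemma~\ref{lem:cov}(a), we may instead draw $r^j\sim\pi_{b^j}$ first and then
$x^j\sim P^{r^j,1/4}$. It follows that $\pi_b$ is invariant under the step
\begin{equation}\label{eq:inner}
 r\mapsto b+B^{1/2}(B^{1/2}u+\xi),\qquad u\sim P^{r,1/4}.
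\end{equation}
By Lemma~\ref{lem:lip} with $t=1/4$, this step contracts $\mathcal W$ by the
factor $e^{1/4}-1\le1/3$. Line~\ref{l:r} differs from \eqref{eq:inner} only in
using $\tilde b=A\T\tilde\theta^j$ and the noise $N_L\xi$. So the law $\nu_L$
of its last iterate satisfies
\[
 \mathcal W(\nu_L,\pi_b)\le3^{-L}\Big(\int|r|^2d\pi_b\Big)^{1/2}
 +\frac32\big(|\tilde b-b|+2^{-L-2}\sqrt n\big).
\]
Unconditionally, $r^j$ has the law of $x/4+\xi/2$, so $\|r^j\|^2\le5/16$.
Write $d_j=\|\tilde b^j-b^j\|$ and $e_j=\|\tilde r^j-r^j\|$. Coupling optimally
given the past, we obtain
\begin{equation}\label{eq:e}
 e_j\le\tfrac32d_j+2^{-L}.
\end{equation}

\emph{Outer loop.} Eliminating $y^j$, both chains obey
\[
 b^{j+1}=\rho b^j+\sigma A\T(Cx^j+\xi),\qquad
 \sigma=\sqrt{\rho(1-\rho^2)},\quad C=\rho(1-\rho)A/\sigma .
\]
Both $\|\sigma A\|_2^2$ and $\|C\|_2^2$ are at most $1/8$, and
$e^{1/8}-1\le1/7$. Lemma~\ref{lem:lip} therefore gives a coupling with
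\begin{equation}\label{eq:d}
 d_{j+1}\le\tfrac18d_j+\tfrac17e_j .
\end{equation}
Starting from $d_1=0$, induction gives $d_j\le2^{-L-2}$ and $e_j\le2^{1-L}$.

\emph{Bias and variance.} Write $g=g_{1/4}$. We have
$\E(x^j|y)=\E(g(r^j)|y)$, and the same with tildes. Hence
$\|\E(\tilde x^j|y)-\E(x^j|y)\|\le e_j\le2^{1-L}$. Also,
\[
 \|\tilde x^j\|\le\|\tilde x^j-g(\tilde r^j)\|+e_j+\|g(r^j)\|\le3 .
\]
The $R$ runs are i.i.d.\ given $y$, and the binomial coefficients sum to less
than $2^k$. This proves (c).

We record one more consequence. The contraction \eqref{eq:inner} gives
$\mathcal W(\pi_b,\pi_{b'})\le\frac32|b-b'|$. So two ideal chains started at
fixed $y$ and $y'$ can be coupled to satisfy \eqref{eq:d}, and \eqref{eq:e}
without its last term. Their initial distance is $\rho|A\T(y-y')|$, and $d_j$
is nonincreasing. Thus $|T^j\mu(y)-T^j\mu(y')|\le\frac32\rho|A\T(y-y')|$ for
$j\ge1$, and
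\begin{equation}\label{eq:xlip}
 |\xh^k(y)-\xh^k(y')|\le2^k|A\T(y-y')| .
\end{equation}

\section{A Three-Point Inequality}

Theorems~\ref{thm:poly} and~\ref{thm:bayes} both rest on a unique continuation
property. Under stability, a function that is almost invisible at low SNR is
also almost invisible at higher SNR.

Let $0<s_0<s_1<s_2<S\le1$. Let $f_s:\R^m\to\R^m$ be smooth, $\kappa$-Lipschitz
and continuous in $s$. Let $M(s,\theta)\in\R^n$ solve
\begin{equation}\label{eq:pde}
 (\partial_s+\mathcal L_s)M=0,\qquad
 \mathcal L_s=f_s\cdot\nabla+\tfrac12\textstyle\sum_i\partial_i^2 .
\end{equation}
Differentiating in $\theta$ gives
\begin{equation}\label{eq:dpde}
 (\partial_s+\mathcal L_s)\nabla M=-\nabla M\,\nabla f_s .
\end{equation}
We evaluate $M$ along the true process \eqref{eq:path}, and assume that $M$,
$\nabla M$ and $\nabla^2M$ have bounded moments of all orders there for
$s\in[s_0,s_2]$. The drift error is $e=A\mu_s-f_s(\theta_s)$, and $\partial_e$
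is the derivative in direction $e$. Put
\[
 v(s)=\|M(s,\theta_s)\|^2,\qquad
 \zeta=\frac2n\int_{s_0}^{s_2}\E\big(|M|\,|\partial_eM|
 +\|\nabla M\|_F\|\partial_e\nabla M\|_F\big)\,ds .
\]

\begin{lemma}\label{lem:three}
If $v(s_1)>0$, $\eta>0$ and $\eta\ge\zeta$, then
\[
 \log\frac{v(s_1)}{v(s_0)+\eta}\le e^{2\kappa S}\log\frac{s_1}{s_0}
 \left[\frac1{\log(s_2/s_1)}\log\frac{v(s_2)+2\eta}{v(s_1)}
 +\frac\zeta\eta\right].
\]
\end{lemma}
\begin{IEEEproof}
Let $v_1=\E\|\nabla M\|_F^2/n$ and $v_2=\E\|\nabla^2M\|_F^2/n$. Since
$d\theta_s=(f_s+e)\,ds+dW_s$, It\^o's formula with \eqref{eq:pde} and
\eqref{eq:dpde} yields
\begin{equation}\label{eq:ito}
 v'=v_1+a_1,\qquad v_1'\ge v_2-2\kappa v_1-|a_2|,\qquad
 \int_{s_0}^{s_2}(|a_1|+|a_2|)\,ds\le\zeta .
\end{equation}
Here $a_1$ and $a_2$ are the terms that contain $e$.

Conditionally on $x$, expand $M(s,sAx+\beta_s)$ in Hermite polynomials of
$\beta_s/\sqrt s$. Let $h_l$ be the squared norm of the part of degree $l$,
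averaged over $x$. Then $v=\sum h_l$, $sv_1=\sum lh_l$ and
$s^2v_2=\sum l(l-1)h_l$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:herm}
 v_1^2\le v\,(v_2+v_1/s).
\end{equation}

Set $V(s)=v(s_0)+\eta+\int_{s_0}^sv_1$. Then $V\ge\eta$ and
$v\le V\le v+2\eta$. By \eqref{eq:ito} and \eqref{eq:herm},
\[
 \frac d{ds}\,\frac{se^{2\kappa s}v_1}{V}
 =\frac{se^{2\kappa s}}V\Big(v_1'+\frac{v_1}s+2\kappa v_1-\frac{v_1^2}V\Big)
 \ge-\frac{e^{2\kappa S}}\eta|a_2| .
\]
So the logarithmic slope $N(s)=sV'(s)/V(s)$ satisfies
$N(s)\le e^{2\kappa S}(N(s')+\zeta/\eta)$ whenever $s\le s'$. Average over
$s'\in[s_1,s_2]$ with weight $ds'/s'$, and integrate over $s\in[s_0,s_1]$ with
weight $ds/s$. The bounds on $V$ then give the claim.
\end{IEEEproof}

The next lemma controls $\zeta$. The point is that a Frobenius norm is bounded
with no factor of the dimension.

\begin{lemma}\label{lem:hess}
Let $S=1$ and $M(1,\cdot)=G$, where $G$ is $\ell$-Lipschitz. Suppose that all
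derivatives of $f_s$ and $G$ of positive order are bounded. Then, for $s<1$
and every vector $e$,
\[
 \|\nabla M\|_2\le\ell\exp(\kappa),\qquad
 \|\partial_e\nabla M\|_F\le\ell\exp(2\kappa)\big((1-s)^{-1/2}+2\kappa\big)|e| .
\]
\end{lemma}
\begin{IEEEproof}
Let $\mathcal P_{s,t}$ be the transition operator of the diffusion with
generator $\mathcal L$, so that $M(s,\cdot)=\mathcal P_{s,1}G$. The first bound
is Gr\"onwall's inequality.

Let $\psi$ be a smooth vector-valued function, bounded together with its
derivatives. Along this diffusion, started at a fixed point at time $s$, put
$a(u)=\E\|\nabla\mathcal P_{u,t}\psi\|_F^2$. The computation \eqref{eq:ito},
now with no drift error, gives $a'\ge-2\kappa a$ and
$\int_s^ta\le\sup|\psi|^2$. Hence
\[
 \|\nabla\mathcal P_{s,t}\psi\|_F\le\exp(\kappa)(t-s)^{-1/2}\sup|\psi| .
\]
For a constant vector $e$, \eqref{eq:dpde} gives
\[
 \partial_eM(s,\cdot)=\mathcal P_{s,1}\partial_eG
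 +\int_s^1\mathcal P_{s,t}\big[\nabla M(t,\cdot)\,\nabla f_t\,e\big]\,dt .
\]
Apply the preceding bound to each term.
\end{IEEEproof}

\section{Proof of Theorem \ref{thm:poly}}\label{app:poly}

Since $\lambda(1-\lambda)^{2k}\le1/(2k)$ on $[0,1]$, the operator $Q(I-T)^k$
and its adjoint satisfy
\begin{equation}\label{eq:spec}
 \|Q(I-T)^kf\|\le\frac{\|f\|}{\sqrt{2k}},\qquad
 \|(I-T)^kQ^*q\|\le\frac{\|q\|}{\sqrt{2k}} .
\end{equation}

\emph{Proof of \eqref{eq:up}.} Let $p$ be the orthogonal projection of $\mu$
on the polynomials of degree at most $D$, so $\|p\|\le1$. The operator $Q^*$
multiplies a monomial of degree $l$ by $\rho^l$ and adds terms of lower degree.
Thus $p=Q^*q$ for a polynomial $q$ of degree at most $D$. Now condition on
$x$. We have
\[
 p(Ax+w)=\E\big(q(\rho Ax+\beta_\rho)\,\big|\,x,w\big),
\]
and $\beta_\rho/\sqrt\rho$ and $w$ are standard Gaussian vectors with
correlation $\sqrt\rho$. This conditional expectation multiplies Hermite
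coefficients of degree $l$ by $\rho^{l/2}$. Averaging over $x$ gives
$\|q\|\le\rho^{-D/2}\|p\|$. By \eqref{eq:land} and \eqref{eq:spec},
\[
 E_k\le\|(I-T)^k(\mu-p)\|+\|(I-T)^kQ^*q\|\le\Ep_D+\rho^{-D/2}/\sqrt{2k}.
\]

\emph{Proof of \eqref{eq:down}.} Write $\xh^k=Q^*q$ with
$q=Q\sum_{j<k}(I-T)^j\mu$. Since $(1-(1-\lambda)^k)^2\le k\lambda$ on $[0,1]$,
we have $\|q\|\le\sqrt k$. Also, $q$ has moments of all orders. Let $S=2\rho$
and $F=\E(q|\theta_S)$. Let $p$ now be the projection of $F$ on the polynomials
in $\theta_S$ of degree at most $D$, and put $G=F-p$. Then $\xh^k=\E(F|y)$, and
$\E(p|y)$ is a polynomial in $y$ of degree at most $D$. So
$\Ep_D\le E_k+\|G\|$, and it remains to bound $\|G\|$.

For $s\le S$ we have $s\Lambda\le1/4$, so Lemma~\ref{lem:cov}(b) gives
\[
 \Cov(Ax|\theta_s)\preceq\kappa I,\qquad \kappa=4\Lambda/3,\qquad \kappa S=1/3 .
\]
We may therefore use the true drift $f_s=A\mu_s$ in Lemma~\ref{lem:three}, with
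$M(s,\theta_s)=\E(G|\theta_s)$ and $\zeta=0$. The moment assumption holds
because the law of $\theta_S$ given $\theta_s=\theta$ is an exponential family
with parameter $\theta/(S-s)$. The derivatives of $M$ are thus multiples of
conditional cumulants of $(G,\theta_S)$. Moreover,
\begin{equation}\label{eq:dual}
 \|G\|^2=\langle G,F\rangle=\langle\E(G|\theta_\rho),q\rangle
 \le\sqrt{k\,v(\rho)} .
\end{equation}
We may assume $G\ne0$, and then $v(\rho)>0$.

We first bound $v$ at a very low SNR. Put $l=D+1$, $\tau=1/(6l)$ and
$s_0=\tau S$. Define
\[
 \phi(\theta)=\E\big(M(s_0,\theta_{s_0})\,|\,\theta_S=\theta\big)
 =\E\,M\big(s_0,\tau\theta+\sqrt{S\tau(1-\tau)}\,\xi\big).
\]
Gaussian integration by parts and Bessel's inequality for the Hermite
polynomials of degree $l$ give
\[
 \frac1n\E\|\nabla^l\phi(\theta_S)\|_F^2
 \le l!\Big(\frac{\tau}{S(1-\tau)}\Big)^lv(s_0).
\]
The negative log-density of $\theta_S$ has Hessian
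$I/S-\Cov(Ax|\theta_S)\succeq2I/(3S)$. Choose a polynomial $p_0$ of degree at
most $D$ with $\E\nabla^i(\phi-p_0)(\theta_S)=0$ for $0\le i\le D$, by fixing
its coefficients from the top degree down. Applying the Brascamp--Lieb
inequality $l$ times,
\[
 \|\phi-p_0\|^2\le l!\Big(\frac{3\tau}{2(1-\tau)}\Big)^lv(s_0)
 \le(3/10)^l\,v(s_0)\le e^{-l}v(s_0).
\]
Since $G$ is orthogonal to $p_0$, we have $v(s_0)=\langle G,\phi-p_0\rangle$.
It follows that $v(s_0)\le e^{-l}\|G\|^2$.

Apply Lemma~\ref{lem:three} with $s_1=\rho$. Use $v(s_2)\le\|G\|^2$, and let
$\eta\downarrow0$ and $s_2\uparrow S$. Writing $X=\log(\|G\|^2/v(\rho))\ge0$,
we get
\[
 l-X\le\frac{e^{2/3}}{\log2}\log(3l)\,X\le3\log(3l)\,X .
\]
Thus $X\ge D/(4\log(3D+3))$. By \eqref{eq:dual}, $\|G\|\le\sqrt k\,e^{-X/2}$,
which proves \eqref{eq:down}.

\section{Proof of Theorem \ref{thm:mp}}\label{app:mp}

We show that $\|u^J-p(y)\|\le\eps/2$ for a polynomial $p$ whose degree depends
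only on $J,\Lambda,\eps$. Then \eqref{eq:up} gives $E_k\le\|u^J-\mu\|+\eps$ for
a suitable $k$. The theorem follows, because
$\|u-x\|^2=\|\mu-x\|^2+\|u-\mu\|^2$ for every function $u$ of $y$. For random
matrices, such polynomial approximations are usually derived from state
evolution, as in \cite{MWein,WZF}. Here we use concentration only. Constants
below never depend on $m$, $n$, the matrices or the prior.

\emph{Step 1: Smoothing.} Convolve each $f_{lj}$ with a narrow Schwartz
probability density whose Fourier transform has compact support. This
preserves the Lipschitz constants, and for a narrow enough density it changes
$u^J$ by at most $\eps/4$ in norm. By Bernstein's inequality for band-limited
functions, the partial derivatives of order $a\ge1$ are now bounded by $C^a$.
So the remainder $\mathcal R$ of the Taylor polynomial of degree $d$, at any
base point $v_0$, satisfies
\begin{equation}\label{eq:taylor}
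 |\mathcal R(v_0+z)|+|\nabla\mathcal R(v_0+z)|\le2^{-d}e^{C(1+|z|)} .
\end{equation}

\emph{Step 2: Norms that are compatible with matrices and products.} For a
map $u:\R^m\to\R^n$, let $\ell(u)$ be its Lipschitz constant,
$u^\circ=u-\E u(y)$, and $\|u\|_{(p)}^p=\frac1n\sum_j\E|u_j(y)|^p$. Suppose
that $u$ is centered and Lipschitz. Lemma~\ref{lem:lip} with $C=A$ gives
$\Pr(|u_j|>t\,\ell(u))\le2e^{-ct^2}$, and so $\|u\|_{(p)}\le C_p\ell(u)$. For
$p\ge2$, the bound $\|u\|_{(p)}^p\le\|u\|\,\|u\|_{(2p-2)}^{p-1}$ then gives
\begin{equation}\label{eq:interp}
 \|u\|_{(p)}\le C_p\,\ell(u)^{1-1/p}\|u\|^{1/p}.
\end{equation}
For $0<\alpha<1$ and centered $u$, define the real interpolation norm
\[
 [u]_\alpha=\inf\sum_i\ell(u^{(i)})^{1-\alpha}\|u^{(i)}\|^\alpha .
\]
The infimum is over $L^2$-convergent series $u=\sum_iu^{(i)}$ of centered
Lipschitz maps. This norm is countably subadditive. It satisfies
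$\|u\|\le C[u]_\alpha$, $[Wu]_\alpha\le\|W\|_2[u]_\alpha$, and
$[u]_\alpha\le C[u]_{\alpha'}$ for $\alpha'\le\alpha$. We need two more
properties.
\begin{enumerate}
\item[(i)] Let $v^1,\dots,v^l$ be centered with Lipschitz constants at most
$C$, and let $|\psi_j(z)|+|\nabla\psi_j(z)|\le e^{C(1+|z|)}$. Then the vector
$\psi(v)$ with components $\psi_j(v_j^1,\dots,v_j^l)$ satisfies
$[\psi(v)^\circ]_\alpha\le C_\alpha$.
\item[(ii)] The componentwise product of centered maps satisfies
\[
 [(z^1\cdots z^a)^\circ]_\alpha\le C_{a,\alpha}\prod_{i=1}^a[z^i]_{\alpha/(4a)} .
\]
\end{enumerate}
To prove them, use the partition of unity
$\chi_q(z)=\max\{0,\,1-\big||z|-q\big|\}$, $q=0,1,\dots$. In (i), the piece
$(\chi_q\psi)(v)$ has Lipschitz constant at most $Ce^{Cq}$ and norm at most
$Ce^{Cq-cq^2}$. Centering increases neither quantity, and the resulting series
converges for every $\alpha>0$.

For (ii), suppose first that each $z^i$ is 1-Lipschitz. The $q$th piece of the
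product has Lipschitz constant at most $C(q+1)^a$. By the Cauchy--Schwarz
inequality, its norm is at most $C(q+1)^ae^{-cq^2}\|z^i\|_{(4)}$ for each $i$.
Use \eqref{eq:interp} with $p=4$, take the geometric mean over $i$, and sum
over $q$. After rescaling, this gives
\[
 [(z^1\cdots z^a)^\circ]_\alpha
 \le C\prod_i\ell(z^i)^{1-\alpha/(4a)}\|z^i\|^{\alpha/(4a)}
\]
for all centered Lipschitz maps. In general, expand each $z^i$ in a series
that nearly attains $[z^i]_{\alpha/(4a)}$. By \eqref{eq:interp}, these series
converge absolutely in $\|\cdot\|_{(2a)}$. So the product can be expanded term
by term, and (ii) follows.

\emph{Step 3: Induction.} Call a centered map \emph{approximable} if, for all
$\alpha$ and $\eta>0$, it lies within $\eta$ in $[\cdot]_\alpha$ of a centered
polynomial of dimension-free degree. Suppose that $(u^i)^\circ$ is approximable
for $i<l$. Then so are $(v^1)^\circ,\dots,(v^l)^\circ$, and these maps have
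bounded Lipschitz constants.

Replace $f_{lj}$ by its Taylor polynomial of degree $d$ at
$(\E v_j^1,\dots,\E v_j^l)$. By \eqref{eq:taylor} and (i), this changes
$(u^l)^\circ$ by at most $C_\alpha2^{-d}$ in $[\cdot]_\alpha$. Fix $d$ to make
this at most $\eta/2$. What remains is a bounded number of centered products of
the $(v^i)^\circ$, each multiplied by a bounded diagonal matrix. Replace the
factors, one at a time, by polynomials that approximate them in
$[\cdot]_{\alpha/(4d)}$. By (ii), the total change can be made at most
$\eta/2$. So $(u^l)^\circ$ is approximable. Taking $l=J$ and adding back the
mean completes the proof.

\section{Proofs of Theorem \ref{thm:bayes} and Proposition \ref{prop:free}}
\label{app:bayes}

\begin{IEEEproof}[Proof of Theorem \ref{thm:bayes}]
Put $\kappa=K\Lambda$ and $h=\eps^2/(64K^2\Lambda)$. Let $k$ be the least
integer with
\begin{equation}\label{eq:k}
 \log\frac{k\eps^4}{32}>e^{2\kappa}\log(8\Lambda)
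 \Big[\frac1h\log\frac{64}{\eps^4}+1\Big].
\end{equation}
It obeys the stated bound. Below, $C$ depends only on $K,\Lambda,\eps$, and we
choose $\delta\le\eps/4$ small in terms of these. Let $g=\mu-\xh^k=(I-T)^k\mu$,
and suppose for contradiction that $\Delta(K)<\delta$ and $\|g\|>\eps$. Take
$s_0=\rho$, $s_1=1-2h$ and $s_2=1-h$.

\emph{The residual at three SNRs.} By \eqref{eq:spec} and $\|g\|\le1$,
\begin{equation}\label{eq:ends}
 \|\E(g|\theta_{s_0})\|\le1/\sqrt{2k},\qquad \|\E(g|\theta_{s_2})\|\le1 .
\end{equation}
By \eqref{eq:cont}, $\|\mu-\mu_{s_1}\|\le\delta+2K\sqrt{\Lambda h}\le\eps/2$.
Since $0\preceq I-T\preceq I$,
\[
 \|g\|^2\le\langle g,\mu\rangle
 =\langle g,\mu-\mu_{s_1}\rangle+\langle\E(g|\theta_{s_1}),\mu_{s_1}\rangle
 \le\frac\eps2\|g\|+\|\E(g|\theta_{s_1})\| .
\]
Therefore
\begin{equation}\label{eq:mid}
 \|\E(g|\theta_{s_1})\|\ge\eps^2/2 .
\end{equation}

\emph{A Lipschitz drift.} There are $K$-Lipschitz maps $\varphi_s$ with
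$\|\mu_s-\varphi_s(A\T\theta_s)\|<\delta$ for all $s$. By mollification, we may
take their derivatives of all positive orders to be bounded. For a fixed map,
the strict inequality persists at nearby $s$, because $\mu_s$ and $\theta_s$
are continuous in $L^2$. So a finite partition of unity on $[0,1]$ lets us take
$\varphi_s$ smooth in $s$ as well. The drift
$f_s(\theta)=A\varphi_s(A\T\theta)$ is $\kappa$-Lipschitz, and its error
satisfies $\|e\|\le\sqrt\Lambda\,\delta$ at every $s$.

Let $G$ be a slight mollification of $\varphi_1(A\T y)-\xh^k(y)$, so that
$\|G-g\|<\delta$. By \eqref{eq:xlip}, $G$ is Lipschitz with constant
$(K+2^k)\sqrt\Lambda$. Let $M$ solve \eqref{eq:pde} with $M(1,\cdot)=G$.
Lemma~\ref{lem:hess} gives $\|\nabla M\|_2\le C$, and hence
$\|\nabla M\|_F\le C\sqrt n$. For $s\le s_2$ it also gives
$\|\partial_e\nabla M\|_F\le C|e|$.

By It\^o's formula,
\[
 \E(G|\theta_s)-M(s,\theta_s)
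 =\E\Big(\int_s^1\partial_eM\,dt\,\Big|\,\theta_s\Big).
\]
So $\|M(s,\theta_s)-\E(g|\theta_s)\|\le C\delta$ for all $s$. The
Cauchy--Schwarz inequality now gives $\zeta\le C\delta$.

\emph{The contradiction.} For small enough $\delta$, \eqref{eq:ends} and
\eqref{eq:mid} imply
\[
 v(s_0)\le1/k,\qquad v(s_1)\ge\eps^4/16,\qquad v(s_2)\le2,\qquad\zeta\le1/k .
\]
Apply Lemma~\ref{lem:three} with $S=1$ and $\eta=1/k$. Since
$\log(s_1/s_0)\le\log(8\Lambda)$ and $\log(s_2/s_1)\ge h$, the result
contradicts \eqref{eq:k}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{prop:free}]
Assume $\Gamma(K)<\infty$ and fix $s$. Let
\[
 F(b)=\log\int\exp\big(b\T x-\tfrac s2|Ax|^2\big)\prod_jP_j(dx_j).
\]
This function is convex, and $\mu_s=\nabla F(A\T\theta_s)$. Define
\[
 \omega(b)=\sup_u\big\{F(b+u)-F(b)-u\T\nabla F(b)-\tfrac K2|u|^2\big\},
\]
so that $\E\,\omega(A\T\theta_s)\le n\Gamma(K)$. Whenever $\omega(b)<\infty$,
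the quadratic
\[
 q_b(b+u)=F(b)+\omega(b)+u\T\nabla F(b)+\tfrac K2|u|^2
\]
lies above $F$. Let $\tilde F=(\sup_bq_b^*)^*$, where $*$ denotes the convex
conjugate and the supremum is over these $b$. The supremum is
$(1/K)$-strongly convex and lies below $F^*$. So $\nabla\tilde F$ is
$K$-Lipschitz, and $F\le\tilde F\le q_b$. For every $u$,
\[
 F(b)+u\T\nabla F(b)\le\tilde F(b+u)
 \le F(b)+\omega(b)+u\T\nabla\tilde F(b)+\tfrac K2|u|^2 .
\]
Optimizing over $u$ gives $|\nabla F(b)-\nabla\tilde F(b)|^2\le2K\omega(b)$.
Take $\varphi=\nabla\tilde F$ in \eqref{eq:Delta}.
\end{IEEEproof}

\begin{thebibliography}{99}

\bibitem{DMM} D.~L. Donoho, A.~Maleki, and A.~Montanari, ``Message-passing
algorithms for compressed sensing,'' \emph{Proc. Nat. Acad. Sci.}, vol.~106,
2009.

\bibitem{GAMP} S.~Rangan, ``Generalized approximate message passing for
estimation with random linear mixing,'' in \emph{Proc. IEEE ISIT}, 2011.

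\bibitem{BM} M.~Bayati and A.~Montanari, ``The dynamics of message passing on
dense graphs, with applications to compressed sensing,'' \emph{IEEE Trans.
Inform. Theory}, vol.~57, 2011.

\bibitem{RP} G.~Reeves and H.~D. Pfister, ``The replica-symmetric prediction
for random linear estimation with Gaussian matrices is exact,'' \emph{IEEE
Trans. Inform. Theory}, vol.~65, 2019.

\bibitem{BMDK} J.~Barbier, N.~Macris, M.~Dia, and F.~Krzakala, ``Mutual
information and optimality of approximate message-passing in random linear
estimation,'' \emph{IEEE Trans. Inform. Theory}, vol.~66, 2020.

\bibitem{CMW} M.~Celentano, A.~Montanari, and Y.~Wu, ``The estimation error of
general first order methods,'' in \emph{Proc. COLT}, 2020.

\bibitem{RSFS} S.~Rangan, P.~Schniter, A.~K. Fletcher, and S.~Sarkar, ``On the
convergence of approximate message passing with arbitrary matrices,''
arXiv:1402.3210.

\bibitem{ADMM} S.~Rangan, A.~K. Fletcher, P.~Schniter, and U.~S. Kamilov,
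``Inference for generalized linear models via alternating directions and Bethe
free energy minimization,'' arXiv:1501.01797.

\bibitem{OAMP} J.~Ma and L.~Ping, ``Orthogonal AMP,'' arXiv:1602.06509.

\bibitem{VAMP} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate
message passing,'' \emph{IEEE Trans. Inform. Theory}, vol.~65, 2019.

\bibitem{DSL} R.~Dudeja, S.~Sen, and Y.~M. Lu, ``Spectral universality of
regularized linear regression with nearly deterministic sensing matrices,''
arXiv:2208.02753.

\bibitem{WZF} T.~Wang, X.~Zhong, and Z.~Fan, ``Universality of approximate
message passing algorithms and tensor networks,'' \emph{Ann. Appl. Probab.},
vol.~34, 2024.

\bibitem{GJKP} N.~Gorini, C.~Jones, D.~Kunisky, and L.~Pesenti, ``Universality
of first-order methods on random and deterministic matrices,''
arXiv:2604.11729.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau, ``A very simple proof of the LSI
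for high temperature spin systems,'' \emph{J. Funct. Anal.}, vol.~276, 2019.

\bibitem{EKZ} R.~Eldan, F.~Koehler, and O.~Zeitouni, ``A spectral condition for
spectral gap: Fast mixing in high-temperature Ising models,'' \emph{Probab.
Theory Relat. Fields}, vol.~182, 2022.

\bibitem{MWu} A.~Montanari and Y.~Wu, ``Provably efficient posterior sampling
for sparse linear regression via measure decomposition,'' arXiv preprint, 2024.

\bibitem{CE} Y.~Chen and R.~Eldan, ``Localization schemes: A framework for
proving mixing bounds for Markov chains,'' in \emph{Proc. IEEE FOCS}, 2022.

\bibitem{HMRW} B.~Huang, S.~Mohanty, A.~Rajaraman, and D.~X. Wu, ``Weak
Poincar\'e inequalities, simulated annealing, and sampling from spherical spin
glasses,'' in \emph{Proc. ACM STOC}, 2025.

\bibitem{SW} T.~Schramm and A.~S. Wein, ``Computational barriers to estimation
from low-degree polynomials,'' \emph{Ann. Statist.}, vol.~50, 2022.

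\bibitem{MWein} A.~Montanari and A.~S. Wein, ``Equivalence of approximate
message passing and low-degree polynomials in rank-one matrix estimation,''
arXiv:2212.06996.

\bibitem{ZK} L.~Zdeborov\'a and F.~Krzakala, ``Statistical physics of
inference: Thresholds and algorithms,'' \emph{Adv. Phys.}, vol.~65, 2016.

\bibitem{Land} L.~Landweber, ``An iteration formula for Fredholm integral
equations of the first kind,'' \emph{Amer. J. Math.}, vol.~73, 1951.

\bibitem{HM} P.~Hall and M.~A. Martin, ``On bootstrap resampling and
iteration,'' \emph{Biometrika}, vol.~75, 1988.

\bibitem{Kol} V.~Koltchinskii, ``Asymptotically efficient estimation of smooth
functionals of covariance operators,'' \emph{J. Eur. Math. Soc.}, vol.~23,
2021.

\bibitem{Eldan} R.~Eldan, ``Thin shell implies spectral gap up to polylog via a
stochastic localization scheme,'' \emph{Geom. Funct. Anal.}, vol.~23, 2013.

\bibitem{AN} S.~Agmon and L.~Nirenberg, ``Lower bounds and uniqueness theorems
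for solutions of differential equations in a Hilbert space,'' \emph{Commun.
Pure Appl. Math.}, vol.~20, 1967.

\bibitem{KP} B.~Klartag and E.~Putterman, ``Spectral monotonicity under
Gaussian convolution,'' \emph{Ann. Fac. Sci. Toulouse Math.}, vol.~32, 2023.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and Geometry
of Markov Diffusion Operators}. Springer, 2014.

\bibitem{MS} D.~Mikulincer and Y.~Shenfeld, ``The Brownian transport map,''
\emph{Probab. Theory Relat. Fields}, vol.~190, 2024.

\end{thebibliography}
\end{document}
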